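\documentclass[11pt]{article}
\usepackage[total={7in,8in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}

\title{Optimal on-diagonal decay for heat kernels on the discrete Heisenberg group and for quasi-periodic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

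\begin{abstract}
We study the heat kernels of non-negative, finitely supported, matrix-valued convolution operators on the discrete Heisenberg group. With no assumption of homogeneity or ellipticity, we prove that the on-diagonal value converges at the rate $O((\log t)^{-2})$ as $t\to\infty$. The general bound previously available was $o((\log t)^{-1})$. The new rate is attained: for the square of the adjacency operator, the on-diagonal value is asymptotic to $32\mathsf{G}^2/(21\zeta(3)\log^2t)$, where $\mathsf{G}$ is Catalan's constant. The upper bound comes from a theorem on analytic one-frequency operators of finite range. For every frequency of finite Diophantine type, it identifies the optimal logarithmic exponent of continuity of their density of states, with no hypothesis on Lyapunov exponents. As an application, we obtain the optimal universal sup-norm bound for convolution powers of complex functions on the Heisenberg group.
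\end{abstract}

\noindent{\small\bf 2020 Mathematics Subject Classification:} Primary 35K08, 47B36; Secondary 43A80, 58J35, 37H15.

\noindent{\small\bf Keywords:} On-diagonal heat kernel asymptotics, Heisenberg group, density of states, convolution powers.

\section{Introduction}

Let $\HH$ be the discrete Heisenberg group. It is generated by $x$ and $y$, subject to the requirement that $z=y^{-1}x^{-1}yx$ be central. On $\ell^2(\HH)$, consider the convolution operators
\begin{equation}\label{eq:J}
J=x+x^{-1}+y+y^{-1}\qquad\mbox{and}\qquad \Lambda=J^2 .
\end{equation}
In suitable coordinates on $\HH=\Z^3$, $J$ is the variable-coefficient difference operator
\[
(Ju)(a,b,c)=\sum_{\pm}\big(u(a\pm1,b,c)+u(a,b\pm1,c\pm a)\big).
\]
The semigroup $e^{-t\Lambda}$ has a convolution kernel $H^t_\Lambda$, and we are interested in
\[
\varphi(t):=H^t_\Lambda(\id)=\|e^{-t\Lambda}\|_{1\to\infty}=\int e^{-t\lambda}\,d\mu_\Lambda(\lambda)
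\]
for large $t$. Here $\mu_\Lambda$ is the spectral measure of $\Lambda$ at the identity.

If $x$ and $y$ commuted, $\Lambda$ would have the symbol $4(\cos\eta+\cos\zeta)^2$ and $\varphi(t)$ would be of order $t^{-1/2}\log t$. Randles and Saloff-Coste \cite{RSC22} studied this decay for constant-coefficient operators whose symbols have no useful scaling. They found, for instance, the rate $t^{-5/8}$ for $(\eta+\zeta^2)^2+\eta^4$, and they suggested that there should be a theory for variable coefficients. For finitely supported operators on $\Z^d$, $\varphi(t)$ always approaches its limit at least polynomially fast \cite{Lo92}. The operator \eqref{eq:J} behaves differently. Theorem \ref{thm:True} gives
\begin{equation}\label{eq:IntroTrue}
\lim_{t\to\infty}(\log t)^2\varphi(t)=\frac{32\,\mathsf{G}^2}{21\,\zeta(3)}\approx1.0636,
\end{equation}
where $\mathsf G=\sum_{j\geq0}(-1)^j(2j+1)^{-2}$.

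Our main result, Theorem \ref{thm:Main}, says that no operator on $\HH$ decays more slowly. For \emph{every} non-negative matrix $\Lambda$ over the complex group ring of $\HH$,
\begin{equation}\label{eq:IntroMain}
\mu_\Lambda((0,\epsilon])\leq\frac{C}{|\log\epsilon|^{2}}\qquad\mbox{and}\qquad \varphi(t)-\varphi(\infty)\leq\frac{C}{(\log t)^2}.
\end{equation}
The same holds on every group of polynomial growth of degree at most five. It also holds for the heat kernel on differential forms on the universal cover of a closed manifold with such a fundamental group. Theorem \ref{thm:Conv} gives the corresponding bound for convolution powers.

Bounds on $\mu_\Lambda$ near zero have been studied at length in the theory of $L^2$-invariants \cite{Lu02}. Lott and L\"uck \cite{LL95} conjectured a power bound on all groups. This holds for virtually abelian groups \cite{Lo92} and virtually free groups \cite{Sa03}. Grabowski \cite{Gr15} and Kotowski and Vir\'ag \cite{KV17} gave counterexamples of exponential growth; those of \cite{KV17} display the singularity $|\log\epsilon|^{-2}$ that Dyson \cite{Dy53} found in random chains. The general upper bounds, on the other hand, rest on the convergence of $\int_{0^+}\log\lambda\,d\mu_\Lambda$ and stop at $o(|\log\epsilon|^{-1})$. See \cite{CS83,Lu94}, and \cite{Bo26} for recent work on logarithmic regularity. Grabowski showed that the exponent $1$ cannot be improved for all groups at once. He also pointed out \cite[Remark 4(iii)]{Gr15} that, outside the virtually abelian and virtually free classes, there was no finitely generated group for which a better rate was known to hold throughout the group ring. The estimate \eqref{eq:IntroMain} supplies such a rate for $\HH$, and \eqref{eq:IntroTrue} shows that it is the best one.

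A partial Fourier transform turns an operator on $\HH$ into a family of quasi-periodic operators on $\Z$, indexed by a frequency $\theta$. Most of our work concerns one frequency at a time. If $\theta$ has Diophantine type $\nu<\infty$, Theorem \ref{thm:QP} shows that the density of states of an analytic finite-range operator satisfies
\begin{equation}\label{eq:IntroQP}
\mu([E-\epsilon,E+\epsilon])\leq C_a|\log\epsilon|^{-a}\qquad\mbox{for all }E\mbox{ and all } a<\frac{\nu}{\nu-1}.
\end{equation}
The threshold is optimal for each such $\theta$, and it is infinite for almost every $\theta$.

The exponent $a=1$ is due to Craig and Simon \cite{CS83}, and it cannot be improved for arbitrary frequencies \cite{ALSZ24}. For Schr\"odinger operators with Diophantine frequency, H\"older continuity is known where the Lyapunov exponent is positive \cite{GS01} and in the almost reducible regime \cite{AJ10}. For $2\times2$ transfer matrices, the argument of Bourgain and Jitomirskaya \cite{BJ02} can be made to yield some gain over $a=1$ at all energies. For larger matrices, Lyapunov exponents are continuous \cite{AJS14}, but the moduli of \cite{DK19} require a gap between exponents. We know of no earlier result that identifies the exponent in \eqref{eq:IntroQP}.

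The quantitative results for cocycles just mentioned use the avalanche principle, which needs such a gap. We replace it with an inequality between determinants, Proposition \ref{prop:Key}. This bounds the failure of additivity of $\log\det$ at one scale by a small multiple of that failure at other scales, plus the fluctuations of $\log\det$. Its proof is modelled on the Levinson--Szeg\H{o} recursion as used in Baxter's theorem \cite{Si05}. The principle that concentration yields a rate of convergence is familiar from Alexander's work \cite{Al97}, and the use of subharmonicity with almost invariance goes back to \cite{BG00,GS01}. Here the fluctuations are in turn bounded by the failure of additivity (Lemma \ref{lem:Fluct}). Closing this loop is what produces the sharp exponents.

\section{Determinants of Banded Operators}\label{sec:Det}

We write $\T=\R/\Z$ and $e(s)=e^{2\pi is}$, and $\|s\|$ is the distance from $s\in\R$ to $\Z$. The symbol $\E$ denotes integration over $\omega\in\T$.

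\begin{definition}
Let $\theta$ be irrational and let $k,r\geq1$. A quasi-periodic operator of frequency $\theta$, size $k$ and range $r$ is a family $\Lambda=\{\Lambda_\omega\}_{\omega\in\T}$ of operators on $\ell^2(\Z;\C^k)$ of the form
\begin{equation}\label{eq:QP}
(\Lambda_\omega u)(j)=\sum_{|i|\leq r}c_i(\omega+j\theta)u(j+i),
\end{equation}
where the $c_i$ are real-analytic $k\times k$ matrix functions on $\T$. If $\Lambda$ is self-adjoint, its density of states is the measure $\mu=\mu_\Lambda$ of mass $k$ given by $\int g\,d\mu=\E\tr g(\Lambda_\omega)(0,0)$.
\end{definition}

For a finite set $I\subseteq\Z$, let $\Lambda_I$ be the compression of $\Lambda_\omega$ to $\ell^2(I;\C^k)$. Comparing moments shows that $n^{-1}\E\tr g(\Lambda_{[0,n)})\to\int g\,d\mu$ for continuous $g$. From now on let $\Lambda\geq0$, and put
\[
d_I=\log\det\Lambda_I,\quad d_n=d_{[0,n)},\quad f(n)=\E d_n,\quad \ell=\int\log\lambda\,d\mu,\quad \gamma(\epsilon)=\int\log\Big(1+\frac{\epsilon}{\lambda}\Big)d\mu,
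\]
with $d_\varnothing=0$. Note that $d_{I+j}(\omega)=d_I(\omega+j\theta)$. The principal minors of a non-negative matrix satisfy the Fischer--Koteljanskii inequality, so
\begin{equation}\label{eq:Fischer}
d_{I\cup I'}+d_{I\cap I'}\leq d_I+d_{I'}.
\end{equation}
Thus $f$ is subadditive and $f(n)/n$ converges to its infimum. For $\Lambda+\epsilon$ in place of $\Lambda$, this limit is $\int\log(\lambda+\epsilon)\,d\mu$. Exchanging the infima over $n$ and $\epsilon$ gives
\[
\ell=\lim_n f(n)/n=\inf_nf(n)/n .
\]

Suppose that $\Lambda=A^*A$, where $A$ has the form \eqref{eq:QP}, and let $c$ be the last coefficient of $A$ that is not identically zero. The restriction of $A$ to $\ell^2(I;\C^k)$ contains a square block-triangular submatrix with translates of $c$ on its diagonal. By the Cauchy--Binet formula,
\begin{equation}\label{eq:Lower}
\ell\geq2\,\E\log|\det c| .
\end{equation}

In the rest of this section we assume that $\ell>-\infty$. Then $f$ is finite, and it is concave by \eqref{eq:Fischer}. We measure the failure of additivity and the fluctuations by
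\[
M(m,n)=f(m)+f(n)-f(m+n),\qquad D(n)=M(n,n),\qquad F(n)=\max_{j\leq n}\E|d_j-f(j)|.
\]

\begin{lemma}\label{lem:M}
The function $M$ is non-negative and non-decreasing in each variable. For $N=2^sm$,
\[
M(m,N)\leq\sum_{j=0}^s2^{-j}D(2^jm)\qquad\mbox{and}\qquad f(m)-m\ell=\sum_{j=0}^\infty2^{-j-1}D(2^jm).
\]
\end{lemma}
\begin{proof}
The first assertion follows from concavity. Summing the identity $f(m)/m-f(2m)/(2m)=D(m)/(2m)$ over dyadic multiples of $m$ gives the formula for $f(m)-m\ell$. By concavity, $f(N+m)-f(N)\geq\frac mN(f(2N)-f(N))=\frac mN(f(N)-D(N))$. Hence
\[
M(m,N)\leq m\Big(\frac{f(m)}m-\frac{f(N)}N\Big)+\frac mND(N)=\sum_{j<s}2^{-j-1}D(2^jm)+2^{-s}D(N).\qedhere
\]
\end{proof}

The next inequality is the key to the article. The coefficient of $M$ in it does not depend on $K$.

\begin{proposition}\label{prop:Key}
If $K$ is even and $2n=Km$, then
\[
D(n)\leq kr\big(M(m,2n)+4K^2F(2n)+2K\big).
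\]
\end{proposition}
\begin{proof}
Fix $\omega$ for which $\Lambda_{[0,2n)}$ is positive definite; almost every $\omega$ will do. This matrix is the Gram matrix of a linearly independent family of vectors. Split $[0,2n)$ into consecutive intervals $I_1,\dots,I_K$ of length $m$, and let $V_i$ be the span of the vectors belonging to $I_i$. Put $V_{ij}=V_i+\dots+V_j$ and $d_{ij}=d_{I_i\cup\dots\cup I_j}$, with the values $\{0\}$ and $0$ when $i>j$. Let $Q_{ij}$ be the least constant such that
\[
\|v_i\|+\dots+\|v_j\|\leq Q_{ij}\|v_i+\dots+v_j\|\qquad\mbox{for all } v_l\in V_l .
\]

For $i<j$, consider the orthogonal complements $Y=V_{i,j-1}\ominus V_{i+1,j-1}$ and $Y'=V_{i+1,j}\ominus V_{i+1,j-1}$, and put
\[
\kappa_{ij}=d_{i,j-1}+d_{i+1,j}-d_{ij}-d_{i+1,j-1}.
\]
Gram determinants are squared volumes, so $e^{-\kappa_{ij}}$ is the product of the squared sines of the principal angles between $Y$ and $Y'$. In particular, each of these sines is at least $e^{-\kappa_{ij}/2}$.

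Write $v\in V_{ij}$ as $v=p+u+u'$ with $p\in V_{i+1,j-1}$, $u\in Y$ and $u'\in Y'$. Then $\|v\|^2=\|p\|^2+\|u+u'\|^2$, while $\|u\|$ and $\|u'\|$ are at most $e^{\kappa_{ij}/2}\|u+u'\|$. So both $p+u\in V_{i,j-1}$ and $u'\in V_{i+1,j}$ have norm at most $e^{\kappa_{ij}/2}\|v\|$, and
\[
Q_{ij}\leq e^{\kappa_{ij}/2}\,(Q_{i,j-1}+Q_{i+1,j}).
\]
Since $Q_{ii}=1$, induction on $j-i$ gives
\[
\log Q_{1K}\leq K+\frac12\sum_{l=1}^{K-1}\max_i\kappa_{i,i+l}.
\]

Now consider the principal angles between $V_{1,K/2}$ and $V_{K/2+1,K}$. Each has sine at least $1/Q_{1K}$. The corresponding off-diagonal block of the Gram matrix has rank at most $kr$, so at most $kr$ of these angles differ from $\pi/2$. Therefore
\begin{equation}\label{eq:Key}
d_{[0,n)}+d_{[n,2n)}-d_{[0,2n)}\leq2kr\log Q_{1K}\leq kr\Big(2K+\sum_{l=1}^{K-1}\max_i\kappa_{i,i+l}\Big).
\end{equation}
The mean of $\kappa_{i,i+l}$ is $\bar\kappa_l=2f(lm)-f((l+1)m)-f((l-1)m)$, and $\E|\kappa_{i,i+l}-\bar\kappa_l|\leq4F(2n)$. Hence $\E\max_i\kappa_{i,i+l}\leq\bar\kappa_l+4KF(2n)$. The means telescope:
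\[
\sum_{l=1}^{K-1}\bar\kappa_l=M(m,2n-m)\leq M(m,2n).
\]
Integrating \eqref{eq:Key} completes the proof.
\end{proof}

\begin{lemma}\label{lem:Fluct}
For positive integers $m$ and $N$,
\[
F(N)\leq2F(m)+2M(m,N)+\max_{n\leq N}\E\Big|\frac1m\sum_{j<m}d_n(\omega+j\theta)-f(n)\Big|.
\]
\end{lemma}
\begin{proof}
Let $n\leq N$ and $0\leq j<m$. By \eqref{eq:Fischer},
\[
d_{[0,n+j)}=d_{[0,n)}+d_{[n,n+j)}-X=d_{[0,j)}+d_{[j,j+n)}-X',
\]
where $X,X'\geq0$ both have mean $M(j,n)\leq M(m,N)$. Thus $\E|d_n(\omega+j\theta)-d_n(\omega)|\leq2F(m)+2M(m,N)$. Now average over $j$.
\end{proof}

\section{On-Diagonal Estimates for Quasi-Periodic Operators}\label{sec:QP}

The \emph{type} $\nu\geq1$ of an irrational number $\theta$ is the infimum of those $\nu'$ for which $\inf_{q\geq1}q^{\nu'}\|q\theta\|>0$. Almost every $\theta$ has type $1$, in which case $\nu/(\nu-1)$ means $\infty$.

\begin{theorem}\label{thm:QP}
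Let $T$ be a self-adjoint quasi-periodic operator of range $r$ with $\det c_r\not\equiv0$, and suppose that its frequency has type $\nu<\infty$. For each $a<\nu/(\nu-1)$, there is a constant $C$ for which
\begin{equation}\label{eq:Modulus}
\mu_T([E-\epsilon,E+\epsilon])\leq C|\log\epsilon|^{-a}
\end{equation}
for all $E\in\R$ and $0<\epsilon<1/2$. In particular, if $T\geq0$, its averaged heat kernel satisfies $\E\tr e^{-tT_\omega}(0,0)=O((\log t)^{-a})$.

For each frequency of type $\nu\in(1,\infty)$, there is such an operator $T\geq0$, with $k=r=1$, for which both estimates fail whenever $a>\nu/(\nu-1)$.
\end{theorem}

The following example proves the last assertion.

\begin{example}\label{ex:Cocycle}
Let $B$ be an analytic $k\times k$ matrix function on $\T$. Put $B_0=I$ and $B_j=B(\omega+(j-1)\theta)\cdots B(\omega)$, and let $\chi_1\geq\dots\geq\chi_k\geq-\infty$ be the Lyapunov exponents of these products. Consider $\Lambda=XX^*$, where
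\[
(Xu)(j)=u(j+1)-B(\omega+j\theta)u(j).
\]
Rows $0,\dots,n-1$ of $X$ form a matrix $(X_0\,|\,X_1)$, where $X_0$ is the block column of index $0$ and $X_1$ is unitriangular. The blocks of $X_1^{-1}X_0$ are $-B_1,\dots,-B_n$, and therefore
\begin{equation}\label{eq:Cocycle}
d_n=\log\det\sum_{j=0}^nB_j^*B_j\qquad\mbox{and}\qquad \ell=2\sum_{i=1}^k\max\{\chi_i,0\}.
\end{equation}
For the second formula, bound the determinant below by $\det(I+B_n^*B_n)$. Bound it above by Hadamard's inequality in an orthonormal basis adapted to the Oseledets filtration.

Now take $k=1$ and $B=1-e(\omega)$. Since $\log|B|=-\sum_{q\geq1}\cos(2\pi q\omega)/q$, we have $\chi_1=\ell=0$. Let $s=\|q\theta\|\leq1/4$ and $n=\lfloor1/(2s)\rfloor$. By \eqref{eq:Cocycle}, $f(n)\geq\E\big|\log|B_n|\big|$. The $q$th Fourier coefficient of $\log|B_n|$ then gives
\[
f(n)\geq\frac{\sin(\pi ns)}{2q\sin(\pi s)}\geq\frac1{10qs}.
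\]
Expand $\det(\Lambda_I+\epsilon)$ in principal minors and keep only the term in which every $(n+1)$st site is deleted. Since $\Lambda$ is tridiagonal, this gives $\gamma(\epsilon)\geq(f(n)+\log\epsilon)/(n+1)$. With $L=1/(20qs)$, we obtain $\gamma(e^{-L})\geq1/(20q)$.

If $1<\nu'<\nu$, then $\|q\theta\|\leq q^{-\nu'}$ for infinitely many $q$. So $\gamma(e^{-L})\geq cL^{-1/(\nu'-1)}$ along a sequence $L\to\infty$. On the other hand, either estimate in Theorem \ref{thm:QP}, with $a>1$, implies that $\mu([0,\epsilon])=O(|\log\epsilon|^{-a})$. Integration by parts then gives $\gamma(e^{-L})=O(L^{1-a})$. Hence $a\leq\nu/(\nu-1)$.
\end{example}

In Section \ref{sec:Heis} we need an estimate whose dependence on $\theta$ is explicit. Fix $0<\sigma<1/2$ and, for real $u,n>0$, put
\[
h(u)=\min\{u^\sigma,u^{1-\sigma}\}\qquad\mbox{and}\qquad W(n)=\sup_{q\geq1}\frac{h(n\|q\theta\|)}{q^{1-\sigma}\|q\theta\|}.
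\]
Then $W(1)\geq1$ and
\begin{equation}\label{eq:Scale}
\lambda^\sigma W(n)\leq W(\lambda n)\leq\lambda^{1-\sigma}W(n)\qquad\mbox{for }\lambda\geq1.
\end{equation}
We say that a function $u$ on $\T$ has \emph{mass at most} $\kappa$ if
\[
u(\omega)=g(\omega)+\int\log|e(\omega)-\zeta|\,d\mathfrak m(\zeta),
\]
where $\mathfrak m\geq0$ is compactly supported in $\C$ and $\mathfrak m(\C)+\Var g\leq\kappa$. For $\kappa\geq1$, we call $\Lambda$ \emph{$\kappa$-regular} if each $d_n$ has mass at most $\kappa n$. The following lemma is proved in Appendix \ref{sec:Tech}.

\begin{lemma}\label{lem:Birkhoff}
Let $\Lambda\geq0$ and $\ell>-\infty$.
\begin{enumerate}
\item If the coefficients of $\Lambda$ are trigonometric polynomials of degree at most $p\geq1$, then $\Lambda$ is $2kp$-regular. If they are holomorphic and bounded by $b$ on a strip about $\T$, then $\Lambda$ is $C(1+|\ell|)$-regular, where $C$ depends only on $k$, $r$, $b$ and the strip.
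\item If $u$ has mass at most $\kappa$, then, for all $\omega$ and all $n\geq1$,
\[
\sum_{j<n}u(\omega+j\theta)-n\E u\leq C_\sigma\kappa W(n).
\]
The left side has mean zero, so its $L^1$ norm is at most $2C_\sigma\kappa W(n)$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:Quant}
Let $0\leq\Lambda\leq1$ be $\kappa$-regular, with $\ell>-\infty$ and $W(1)<\infty$, and put
\[
\Psi(n)=\kappa W(n)+|\ell|n^\sigma .
\]
There is a constant $C_0$, depending only on $k$, $r$ and $\sigma$, such that for all real $n\geq1$ and $L=C_0\Psi(n)$,
\[
\gamma(e^{-L})\leq\frac{CL}{n}\qquad\mbox{and}\qquad\mu([0,e^{-2L}])\leq\frac{C}{n}.
\]
Here $C$ also depends only on $k$, $r$ and $\sigma$. The second estimate holds trivially for $0<n<1$.
\end{proposition}

\begin{proof}
Throughout, $C$ depends only on $k$, $r$ and $\sigma$. Note that $d_I\leq0$, that $\Psi$ satisfies \eqref{eq:Scale}, and that $\Psi(n)\geq n^\sigma$ for $n\geq1$. Until the end of Step 3, the numbers $m,n,N,K,K'$ are powers of two.

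\emph{Step 1: the means.} For $\eta>0$, put $\Psi_\eta(n)=\Psi(n)+\eta n$. Then $\lambda^\sigma\Psi_\eta(n)\leq\Psi_\eta(\lambda n)\leq\lambda\Psi_\eta(n)$ for $\lambda\geq1$. We have
\begin{equation}\label{eq:Apriori}
D(n)\leq2|\ell|n\qquad\mbox{and}\qquad F(n)\leq C\kappa W(1)n,
\end{equation}
the latter by Lemma \ref{lem:Birkhoff} applied to a sum with one term. So
\[
\alpha=\sup_n\frac{D(n)}{\Psi_\eta(n)}\qquad\mbox{and}\qquad\alpha'=\sup_n\frac{F(n)}{\Psi_\eta(n)}
\]
are finite. For $K\leq N$, Lemma \ref{lem:M} gives
\[
M(N/K,N)\leq\alpha\Psi_\eta(N)\sum_{j\geq0}2^{-j}(2^j/K)^\sigma\leq4K^{-\sigma}\alpha\Psi_\eta(N).
\]
Apply Proposition \ref{prop:Key} when $2n\geq K$, and \eqref{eq:Apriori} otherwise. This gives
\begin{equation}\label{eq:alpha}
\alpha\leq8krK^{-\sigma}\alpha+8krK^2\alpha'+2krK.
\end{equation}
Next, apply Lemma \ref{lem:Fluct} with $m=N/K'$ when $N\geq K'$, and \eqref{eq:Apriori} otherwise. By Lemma \ref{lem:Birkhoff}, the last term in Lemma \ref{lem:Fluct} is at most $CK'\kappa W(m)$. Hence
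\begin{equation}\label{eq:alphaprime}
\alpha'\leq2(K')^{-\sigma}\alpha'+8(K')^{-\sigma}\alpha+CK'.
\end{equation}
Choose $K$ so that $8krK^{-\sigma}\leq1/4$, and then $K'$ so that $128krK^2(K')^{-\sigma}\leq1/4$. Now \eqref{eq:alphaprime} gives $\alpha'\leq16(K')^{-\sigma}\alpha+C$, and \eqref{eq:alpha} becomes $\alpha\leq\alpha/2+C$. Letting $\eta\to0$, we find that $D(n)\leq C\Psi(n)$. By Lemma \ref{lem:M} and \eqref{eq:Scale},
\begin{equation}\label{eq:Rate}
0\leq f(n)-n\ell\leq C\Psi(n).
\end{equation}

\emph{Step 2: a uniform upper bound.} Put
\[
U(n)=\max_{j\leq n}\,\sup_\omega\big(d_j(\omega)-j\ell\big),
\]
so that $0\leq U(n)\leq n|\ell|$. Let $m\leq j\leq n$. For each residue $s$ modulo $m$, split $[0,j)$ into the intervals $[i,i+m)\subseteq[0,j)$ with $i\equiv s$, and at most two intervals of length less than $m$. Apply \eqref{eq:Fischer} and average over $s$. With Lemma \ref{lem:Birkhoff}, this gives
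\[
d_j(\omega)-j\ell\leq2U(m)+\frac1m\sum_{i=0}^{j-m}\big(d_m(\omega+i\theta)-m\ell\big)\leq2U(m)+\frac nm\big(f(m)-m\ell\big)+C\kappa W(n).
\]
By \eqref{eq:Rate}, $U(n)\leq2U(n/K)+CK\Psi(n)$ for $n\geq K$. Since $2\Psi(n/K)\leq2K^{-\sigma}\Psi(n)\leq\Psi(n)/2$, induction yields $U(n)\leq C\Psi(n)$.

\emph{Step 3: perturbation.} We expand
\[
\det(\Lambda_{[0,n)}+\epsilon)=\sum_S\epsilon^{|S|}\Delta_S ,
\]
where $S$ ranges over the subsets of $[0,n)\times\{1,\dots,k\}$ and $\Delta_S$ is the principal minor on the complement of $S$. The sites that $S$ does not meet form at most $|S|+1$ intervals, of total length at least $n-|S|$. All diagonal entries are at most $1$, and $\ell\leq0$. Fischer's inequality therefore gives
\[
\Delta_S\leq\exp\big((n-|S|)\ell+(|S|+1)U(n)\big),
\]
and so
\[
\det(\Lambda_{[0,n)}+\epsilon)\leq e^{n\ell+U(n)}\big(1+\epsilon e^{U(n)+|\ell|}\big)^{kn}.
\]
Since $\ell+\gamma(\epsilon)\leq n^{-1}\E\log\det(\Lambda_{[0,n)}+\epsilon)$, we conclude that
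\begin{equation}\label{eq:gamma}
\gamma(\epsilon)\leq\frac{U(n)}n+k\epsilon e^{U(n)+|\ell|}.
\end{equation}

Finally, given a real $n\geq1$, apply \eqref{eq:gamma} to the power of two $n'\in[n,2n)$. Choose $C_0\geq1$ so that $U(n')+|\ell|\leq L/2$. Then $\gamma(e^{-L})\leq L/n+ke^{-L/2}\leq CL/n$, because $n\leq L^{1/\sigma}$. The second estimate follows, since $\log(1+e^{-L}/\lambda)\geq L$ for $\lambda\leq e^{-2L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QP}]
Let $\nu'>\nu$ and $\sigma<1/(1+\nu')$, and put $\beta=1-(1-\sigma)/\nu'$. Then $\sigma\leq\beta\leq1-\sigma$, so $h(u)\leq u^\beta$. With $s=\|q\theta\|$, we have $q^{-1}\leq Cs^{1/\nu'}$. Therefore
\[
W(n)\leq C\sup_sh(ns)s^{-\beta}\leq Cn^\beta .
\]
We may assume that $E$ lies in a bounded set. Let $\Lambda=c(T-E)^2$, with a fixed $c>0$ for which $\Lambda\leq1$. By \eqref{eq:Lower} and Lemma \ref{lem:Birkhoff}, both $|\ell|$ and $\kappa$ are bounded uniformly in $E$. Given a large $L$, solve $C_0\Psi(n)=L$. Then $n\geq c'L^{1/\beta}$, and Proposition \ref{prop:Quant} gives
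\begin{equation}\label{eq:Beta}
\gamma(e^{-L})\leq CL^{1-1/\beta}\qquad\mbox{and}\qquad\mu_\Lambda([0,e^{-2L}])\leq CL^{-1/\beta}.
\end{equation}
Since $1/\beta\to\nu/(\nu-1)$ as $\nu'\to\nu$ and $\sigma\to0$, this proves \eqref{eq:Modulus}. The heat kernel estimate follows by splitting $\int e^{-t\lambda}d\mu_T$ at $\lambda=t^{-1/2}$.
\end{proof}

\section{On-Diagonal Asymptotics on the Heisenberg Group}\label{sec:Heis}

Let $G$ be a countable group and let $\Lambda$ be a self-adjoint $k\times k$ matrix over $\C G$, acting on $\ell^2(G;\C^k)$ by convolution. Let $\tau$ denote the trace of a convolution kernel at the identity, and define $\mu_\Lambda$ by $\int g\,d\mu_\Lambda=\tau(g(\Lambda))$. For $\Lambda\geq0$, put $\varphi(t)=\tau(e^{-t\Lambda})$, so that $\varphi(\infty)=\mu_\Lambda(\{0\})$.

\begin{theorem}\label{thm:Main}
Suppose that a subgroup of finite index in $G$ embeds in $\HH\times\Z^d$ for some $d\geq0$. For every non-negative matrix $\Lambda$ over $\C G$, there is a constant $C$ for which
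\[
\mu_\Lambda((0,\epsilon])\leq\frac C{|\log\epsilon|^2}\qquad\mbox{and}\qquad\varphi(t)-\varphi(\infty)\leq\frac C{(\log t)^2}
\]
for $0<\epsilon<1/2$ and $t>2$. Further, for every self-adjoint and non-central $T\in\C\HH$, there is a constant $C$ for which $\mu_T([E-\epsilon,E+\epsilon])\leq C|\log\epsilon|^{-2}$ for all $E\in\R$ and $0<\epsilon<1/2$.
\end{theorem}

\begin{remark}
By Gromov's theorem and the Bass--Guivarc'h formula, a group of polynomial growth of degree at most five is virtually $\Z^d$, $\HH$ or $\HH\times\Z$. The theorem applies to all of these.
\end{remark}

\begin{remark}
If such a bound held uniformly along a chain of finite quotients, their determinants would converge to the Fuglede--Kadison determinant; see the introduction of \cite{Gr15}. Kammeyer \cite{Ka26} has shown that this convergence can fail on $\HH$. So the theorem has no analogue that is uniform over quotients, in contrast to L\"uck's bound \cite{Lu94}.
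\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $\Gamma=\HH\times\Z^d$. We first show that every non-zero $A\in\C\Gamma$ satisfies
\begin{equation}\label{eq:Scalar}
\mu_{A^*A}([0,\epsilon])\leq C|\log\epsilon|^{-2}.
\end{equation}
For $(\omega,\theta,\xi)\in\T^{2+d}$, represent $\Gamma$ on $\ell^2(\Z)$ by
\begin{equation}\label{eq:Rep}
x\mathbf e_j=\mathbf e_{j+1},\qquad y\mathbf e_j=e(\omega+j\theta)\mathbf e_j,\qquad z=e(\theta),
\end{equation}
and let $\Z^d$ act by the character $\xi$. The average of $\langle g\mathbf e_0,\mathbf e_0\rangle$ over the parameters is $1$ if $g=\id$ and $0$ otherwise. Consequently, $\mu_{A^*A}$ is the average over $(\theta,\xi)$ of the densities of states $\mu_{\theta,\xi}$ of the quasi-periodic operators representing $A^*A$.

Normalize so that $\sum_g|A(g)|\leq1$. These operators then lie between $0$ and $1$, and their coefficients are trigonometric polynomials. By Lemma \ref{lem:Birkhoff}, they are $\kappa$-regular with $\kappa$ independent of $(\theta,\xi)$. The coefficient of the lowest power of $x$ in $A$ is a non-zero trigonometric polynomial $c(\omega,\theta,\xi)$. By \eqref{eq:Lower}, $|\ell_{\theta,\xi}|\leq2\E\big|\log|c|\big|$. The logarithm of a non-zero trigonometric polynomial lies in every $L^p$ with $p<\infty$, so $\ell_{\theta,\xi}\in L^3(\T^{1+d})$.

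Take $\sigma=1/3$, so that $W(1)<\infty$ for almost every $\theta$. Given $L\geq1$, define $n=n(\theta,\xi)>0$ by $C_0\Psi(n)=L$. One of the two terms of $\Psi(n)$ is at least $L/(2C_0)$. So either $1/n\leq C|\ell|^3L^{-3}$, or
\[
h(n\|q\theta\|)\geq c_1Lq^{2/3}\|q\theta\|\qquad\mbox{for some }q\geq1,
\]
where $c_1=1/(4C_0\kappa)$. By Proposition \ref{prop:Quant},
\[
\mu_{\theta,\xi}([0,e^{-2L}])\leq\frac Cn\leq\frac{C|\ell_{\theta,\xi}|^3}{L^3}+C\sum_{q\geq1}\frac{\|q\theta\|}{h^{-1}(c_1Lq^{2/3}\|q\theta\|)}.
\]
Here $h^{-1}(v)=\max\{v^3,v^{3/2}\}$, and $\|q\theta\|$ is uniformly distributed on $[0,1/2]$. The integral over $\theta$ of the $q$th summand is therefore at most
\[
\frac{2}{c_1^2L^2q^{4/3}}\int_0^\infty\frac{v\,dv}{h^{-1}(v)}=\frac{6}{c_1^2L^2q^{4/3}}.
\]
Summing over $q$ proves \eqref{eq:Scalar}.

Let $T\in\C\HH$ be self-adjoint and non-central. After exchanging $x$ and $y$ if necessary, the lowest power of $x$ in $T$ is negative. Its coefficient in $A=T-E$ does not depend on $E$. So the constant in \eqref{eq:Scalar} is uniform for $E$ in a bounded set, which proves the last assertion.

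Now let $\Lambda$ be a $k\times k$ matrix over $\C\Gamma$. The ring $\C\Gamma$ is a Noetherian domain, so it has a skew field of fractions. Gaussian elimination and clearing of denominators give matrices $P,P'$ over $\C\Gamma$, invertible over the skew field, with
\[
P\Lambda P'=\operatorname{diag}(A,\dots,A,0,\dots,0).
\]
Here a non-zero $A\in\C\Gamma$ is repeated $s$ times. By \eqref{eq:Scalar}, every non-zero element of $\C\Gamma$ is injective with dense range. The same is then true of $P$ and $P'$, since each has a left multiple and a right multiple that are non-zero scalar matrices. Hence $\mu_\Lambda((0,\infty))=s$.

The generalized singular values of $P\Lambda P'$ are at most $\|P\|\|P'\|$ times those of $\Lambda$ \cite[Lemma 2.5]{FK86}. Thus $\mu_\Lambda((\epsilon,\infty))\geq s\,\mu_{A^*A}((C\epsilon^2,\infty))$, and so
\[
\mu_\Lambda((0,\epsilon])\leq s\,\mu_{A^*A}([0,C\epsilon^2])\leq C'|\log\epsilon|^{-2}.
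\]

A matrix over $\C G$ may be viewed as a larger matrix over the group ring of a subgroup of finite index. This multiplies its spectral measure by the index. Embedding that subgroup in $\Gamma$ does not change the measure, so the estimate holds on $G$. Finally, $\varphi(t)-\varphi(\infty)\leq\mu_\Lambda((0,t^{-1/2}])+ke^{-\sqrt t}$.
\end{proof}

\begin{corollary}
Let $X$ be a closed Riemannian manifold whose fundamental group is as in Theorem \ref{thm:Main}. The trace over a fundamental domain of the heat kernel on $p$-forms of the universal cover equals $b_p^{(2)}(\widetilde X)+O((\log t)^{-2})$ as $t\to\infty$.
\end{corollary}
\begin{proof}
Near zero, the spectral distribution functions of the de Rham and cellular complexes agree up to a dilation of the variable \cite[Theorem 2.68]{Lu02}. The cellular Laplacian is a non-negative matrix over the group ring, so Theorem \ref{thm:Main} applies.
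\end{proof}

Our introductory example shows that both parts of Theorem \ref{thm:Main} are optimal.

\begin{theorem}\label{thm:True}
For $J=x+x^{-1}+y+y^{-1}$,
\[
\lim_{\epsilon\to0}|\log\epsilon|^2\,\mu_J([-\epsilon,\epsilon])=c_0:=\frac{8\,\mathsf G^2}{21\,\zeta(3)}.
\]
Consequently, \eqref{eq:IntroTrue} holds for $\Lambda=J^2$.
\end{theorem}

The proof counts small eigenvalues by the alternating rises and falls of a sequence, an idea of Kotowski and Vir\'ag \cite{KV17}. Given a real sequence $s=(s_0,\dots,s_{n-1})$ and $L>0$, call $[a,b]$ an \emph{$L$-link} if $b-a$ is positive and odd and $(-1)^a(s_b-s_a)\leq-L$. Let $Z_L(s)$ be the largest size of a family of $L$-links $[a_i,b_i]$ in which $b_i\leq a_{i+1}$ and the $a_i$ alternate in parity. The next two lemmas are proved in Appendix \ref{sec:Tech}.

\begin{lemma}\label{lem:Jacobi}
Let $J_n$ be the symmetric tridiagonal matrix on $\{0,\dots,n-1\}$ with zero diagonal and entries $w_j>0$ between $j$ and $j+1$. Put $S_j=\sum_{i<j}(-1)^i\log w_i$. Then $J_n$ has at least $Z_L(S)-1$ eigenvalues of modulus at most $2e^{-L}$, and at most $Z_L(S)+1$ eigenvalues of modulus at most $e^{-L}/n$.
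\end{lemma}

\begin{lemma}\label{lem:Arcs}
Let $w_j=|1-e(\omega+j\theta)|$ and $n=\lceil L^3\rceil$. For every $\rho>0$,
\[
\lim_{L\to\infty}\frac{L^2}n\iint Z_{\rho L}(S)\,d\omega\,d\theta=\frac{c_0}{\rho^2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:True}]
The automorphism $x\mapsto x$, $y\mapsto xy$ carries $J$ to $x(1+y)+(1+y^{-1})x^{-1}$; this is the chiral gauge of \cite{JK19}. Use the representation \eqref{eq:Rep}, translate $\omega$ by $1/2$, and conjugate by a diagonal unitary. The result is the Jacobi matrix with the weights $w_j$ of Lemma \ref{lem:Arcs}.

Removing one bond is a perturbation with one eigenvalue of each sign. It therefore changes the number of eigenvalues in a half-line by at most one. Cut a long interval into pieces of length $n$ and pass to the limit. This shows that, for each interval $I\subseteq\R$, $n\mu_J(I)$ differs by at most $2$ from the mean number of eigenvalues of $J_n$ in $I$. Lemma \ref{lem:Jacobi} now gives
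\[
n\mu_J\big(\{|\lambda|\leq e^{-\rho L}/n\}\big)-3\leq\iint Z_{\rho L}(S)\,d\omega\,d\theta\leq n\mu_J\big(\{|\lambda|\leq2e^{-\rho L}\}\big)+3.
\]
Take $L=|\log\epsilon|$ and $n=\lceil L^3\rceil$. Use the first inequality with $\rho<1$ and the second with $\rho>1$. Lemma \ref{lem:Arcs} gives the asserted limit as $\rho\to1$.

It follows that $\mu_\Lambda([0,\lambda])\sim4c_0|\log\lambda|^{-2}$. This function is slowly varying, so $\varphi(t)\sim\mu_\Lambda([0,1/t])$, which is \eqref{eq:IntroTrue}.
\end{proof}

\section{An Application to Convolution Powers}

Let $\phi$ be a finitely supported complex function on $\Z$ which is not supported at one point. Its normalized convolution powers decay in sup-norm like $n^{-1/m}$ for some integer $m$ \cite{RSC15}. The corresponding question on $\Z^d$ is studied in \cite{RSC17,RSC22}. On $\HH$, we have the following universal bound.

\begin{theorem}\label{thm:Conv}
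Let $\phi:\HH\to\C$ have finite support with more than one point, and normalize it so that convolution by $\phi$ has norm $1$ on $\ell^2(\HH)$. Then, for $n\geq2$,
\[
\|\phi^{(n)}\|_\infty\leq\frac C{(\log n)^2}.
\]
For $\phi=\delta_{\id}-J^2/16$, we have $\|\phi^{(n)}\|_\infty\sim4c_0(\log n)^{-2}$.
\end{theorem}
\begin{proof}
Put $\Lambda=1-\phi^*\phi\geq0$. Since $\HH$ is orderable, the units of $\C\HH$ are supported at single points, and so $\Lambda\neq0$. By \eqref{eq:Scalar}, $\mu_\Lambda(\{0\})=0$. The noncommutative H\"older inequality \cite[Theorem 4.2]{FK86} gives, for each $g\in\HH$,
\[
|\phi^{(n)}(g)|=|\tau(g^{-1}\phi^n)|\leq\tau(|\phi|^n)=\tau\big((1-\Lambda)^{n/2}\big)\leq\tau(e^{-n\Lambda/2}).
\]
The bound now follows from Theorem \ref{thm:Main}.

In the example, $\phi$ is a non-negative operator of norm $1$. Hence $\|\phi^{(n)}\|_\infty=\phi^{(n)}(\id)=\int(1-\lambda/16)^n\,d\mu_{J^2}$. By slow variation, this is asymptotic to $\mu_{J^2}([0,1/n])$.
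\end{proof}

\section{Discussion}

\subsection{Lyapunov exponents}

Because the constants in Proposition \ref{prop:Quant} are uniform, it also controls perturbations of the coefficients. For frequencies of finite type, this gives a modulus of continuity for the Lyapunov exponents studied in \cite{AJS14}. Neither invertibility nor a gap between exponents is needed.

\begin{corollary}
Let $\theta$ have type $\nu<\infty$ and let $a<1/(\nu-1)$. Fix $k$, a strip about $\T$ and $b\geq1$. There is a constant $C$ with the following property. If $B$ and $B'$ are $k\times k$ matrix functions, holomorphic and bounded by $b$ on the strip, and $\sup_\T\|B-B'\|\leq\epsilon<1/2$, then their Lyapunov exponents satisfy
\[
\big|\max\{\chi_i,-b\}-\max\{\chi_i',-b\}\big|\leq C|\log\epsilon|^{-a}\qquad\mbox{for }i=1,\dots,k.
\]
\end{corollary}
\begin{proof}
We may assume that $\epsilon$ is small. For $|s|\leq b$, let $\Lambda_s$ and $\Lambda_s'$ be the operators of Example \ref{ex:Cocycle} associated to $e^sB$ and $e^sB'$. They have uniformly bounded coefficients and $\ell\geq0$. After they are divided by a constant, \eqref{eq:Beta} holds for them uniformly. Since $\Lambda_s'\leq\Lambda_s+C\epsilon$, monotonicity of the determinant gives
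\[
\ell(\Lambda_s')\leq\ell(\Lambda_s)+\gamma(C\epsilon)\leq\ell(\Lambda_s)+C|\log\epsilon|^{-a}.
\]
The same holds with $B$ and $B'$ exchanged. By \eqref{eq:Cocycle}, the function
\[
g(s)=\sum_j\big(\max\{\chi_j+s,0\}-\max\{\chi_j'+s,0\}\big)
\]
is $O(|\log\epsilon|^{-a})$ on $[-b,b]$. If $\chi_i>\chi_i'$, then $g$ has slope at least $1$ between $-\chi_i$ and $-\chi_i'$. The assertion follows.
\end{proof}

\subsection{Future Directions}

We have not been able to extend Theorem \ref{thm:Main} to all groups of polynomial growth. Two features of the proof stand in the way. Proposition \ref{prop:Key} needs the interface between adjacent blocks to have bounded rank, which fails for the five-dimensional Heisenberg group. Lemma \ref{lem:Birkhoff} needs $d_n$ to have mass $O(n)$, which fails for the skew-shifts that arise from groups of step three. It would be interesting to know whether $(\log t)^{-2}$ is still the slowest decay on those groups.

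For frequencies of bounded type, Theorem \ref{thm:QP} gives every power of the logarithm but not H\"older continuity. The latter would follow from \eqref{eq:gamma} if one could prove that $U(n)=O(\log n)$.

\appendix
\section{Technical Estimates}\label{sec:Tech}

\begin{proof}[Proof of Lemma \ref{lem:Birkhoff}]
In the polynomial case, $e^{d_n}$ is a trigonometric polynomial of degree at most $kpn$. It is therefore a constant times a product of at most $2kpn$ factors $|e(\omega)-\zeta|$.

In the analytic case, $d_n$ extends to a subharmonic function of $e(\omega)$ on a fixed annulus. It is at most $Cn$ there, and its supremum on the unit circle is at least $n\ell$. We use the Riesz representation in the form of \cite[Lemma 2.2]{GS08}. It states that, on a relatively compact subdomain, a subharmonic function is the sum of a logarithmic potential and a harmonic function. The mass of the potential and the interior oscillation of the harmonic part are bounded by a constant times the difference between the suprema over the domain and the subdomain. Together with the interior gradient estimate for harmonic functions, this proves the first item.

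For the second item, let $q_0,q_1,\dots$ be the denominators of the convergents of $\theta$. For $q=q_i$, the Denjoy--Koksma inequality \cite{He79} states that $|\sum_{j<q}g(\omega+j\theta)-q\E g|\leq\Var g$. Let $v=\log|e(\omega)-\zeta|$. After subtracting a constant, we may assume that $|\zeta|\leq1$. The function $\max\{v,-\log q\}\geq v$ has variation at most $2\log(2q)$ and mean at most $\E v+C/q$. Hence
\[
\sum_{j<q}u(\omega+j\theta)-q\E u\leq C\kappa\log(2q).
\]
Write $n=\sum_ib_iq_i$ greedily, so that $0\leq b_i\leq\min\{n,q_{i+1}\}/q_i$. With $s=\|q_i\theta\|\leq1/q_{i+1}$, we have
\[
b_i\leq\frac{\min\{ns,1\}}{q_is}\leq\frac{h(ns)}{q_is}\leq q_i^{-\sigma}W(n).
\]
Since $q_{i+2}\geq2q_i$, the sum $\sum_iq_i^{-\sigma}\log(2q_i)$ is bounded in terms of $\sigma$ alone. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Jacobi}]
For $b-a$ positive and odd, put
\[
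R(a,b)=\frac{w_aw_{a+2}\cdots w_{b-1}}{w_{a+1}w_{a+3}\cdots w_{b-2}}=\exp\big((-1)^a(S_b-S_a)\big).
\]
Thus $[a,b]$ is an $L$-link exactly when $R(a,b)\leq e^{-L}$.

Let $[a,b]$ and $[a',b']$ be consecutive links in an optimal family. Choose $v\neq0$, supported on the sites of $(a,b')$ that have the parity of $b$, with $J_nv=0$ on $(a,b')$. Then $J_nv$ is supported on $\{a,b'\}$, where it has moduli $R(a,b)|v_b|$ and $R(a',b')|v_{a'}|$. So $\|J_nv\|^2\leq2e^{-2L}\|v\|^2$. These $Z_L(S)-1$ vectors have disjoint supports, and each site lies in the support of at most two of their images. Hence $\|J_nv\|\leq2e^{-L}\|v\|$ on their span, which gives the lower bound.

For the upper bound, consider the compression of $J_n$ to an interval with left endpoint $c$ and an even number of sites. It is invertible. The non-zero entries of its inverse are $\pm1/R(a,b)$, where $a<b$, $a\equiv c$ and $b\not\equiv c$ modulo $2$, together with their transposes. If the interval contains no link with $a\equiv c$, the inverse has norm less than $ne^L$.

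Put $c_1=0$. Given $c_i$, let $c_{i+1}$ be the least right endpoint of a link $[a,b]$ with $a\geq c_i$ and $a\equiv c_i$, and delete the site $c_{i+1}-1$. When no such link remains, delete the last site if the final piece has an odd number of sites. At most $Z_L(S)+1$ sites are deleted, and every remaining piece is of the kind just described. Cauchy interlacing completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Arcs}]
In this proof, $\E$ integrates over both $\omega$ and $\theta$, and $\E_\omega$ over $\omega$ alone. Let $K=\lceil(\log L)^3\rceil$. Split the series $\log|1-e(s)|=-\sum_{l\geq1}\cos(2\pi ls)/l$ into the terms $l\leq K$ and $l>K$, and write $S=S'+S''$ accordingly.

\emph{High frequencies.} Let $V(s)$ be the maximum of $\sum_i(s_{b_i}-s_{a_i})^2$ over families of non-overlapping intervals. Each interval is a union of at most $C\log n$ dyadic intervals. So $V(s)$ is at most $C\log n$ times the sum of the squared increments of $s$ over all dyadic intervals. The variables $\omega+j\theta$ are pairwise independent. The increments of $S''$ are therefore orthogonal, with variance at most $1/K$, and
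\[
\E V(S'')\leq Cn(\log n)^2/K=o(n).
\]
Fix $0<\eta<\rho$. In an alternating family of links, at most $V(S'')/(\eta L)^2$ have an $S''$-increment of modulus greater than $\eta L$. Delete these, and at most as many others to restore alternation. This gives
\[
Z_{(\rho+\eta)L}(S')-\frac{2V(S'')}{\eta^2L^2}\leq Z_{\rho L}(S)\leq Z_{(\rho-\eta)L}(S')+\frac{2V(S'')}{\eta^2L^2}.
\]
It therefore suffices to prove the lemma with $S'$ in place of $S$.

\emph{Low frequencies.} We have
\[
S_j'=-\operatorname{Re}\sum_{l\leq K}\frac{e(l\omega)}l\,\frac{1-(-e(l\theta))^j}{1+e(l\theta)}.
\]
Consider the arcs $\theta=p/q+\delta$, $|\delta|\leq L^{-1/2}$, where $p/q\in\T$ is reduced and $q\leq2K$ is even. They are disjoint for large $L$. Off these arcs, $\|l\theta-1/2\|>L^{-1/2}$ for all $l\leq K$. There $S'=o(L)$ uniformly, and so $Z_{\rho L}(S')=0$.

On an arc, $e(lp/q)=-1$ exactly when $l=mq/2$ with $m$ odd. All other $l\leq K$ have $\|l\theta-1/2\|\geq1/(2q)$, and they contribute $O(K\log K)$. For $l=mq/2$, use $(e(l\delta)-1)^{-1}=(2\pi il\delta)^{-1}+O(1)$. Uniformly over the arcs, we obtain $S_j'=\Sigma_j-\Sigma_0+o(L)$, where
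\[
\Sigma_j=-\frac2{\pi q^2\delta}\,\Phi_{2K/q}\Big(\frac{q(\omega+j\delta)}2\Big)\qquad\mbox{and}\qquad\Phi_N(s)=\sum_{m\leq N,\ m\ \mathrm{odd}}\frac{\sin(2\pi ms)}{m^2}.
\]
The $\Phi_N$ converge uniformly to a function $\Phi$ with $\Phi'(s)=\pi\log|\cot\pi s|$. Thus $\Phi$ alternately increases and decreases, on intervals of length $1/2$, between the values $-\mathsf G$ and $\mathsf G$.

Write $\delta=v/(q^2L)$, and fix $p/q$ and $v\neq0$. Up to an error $o(L)$, the sequence $S'$ oscillates with total height $4\mathsf GL/(\pi|v|)$. It passes through $nq|\delta|+O(1)$ intervals of monotonicity of $\Phi$, in steps that tend to zero. If the height is less than $\rho L$, there are no links for large $L$. If it is greater, each complete interval of monotonicity contains a link, whose endpoints may be taken near the ends with the required parities. Conversely, the links of an alternating family must meet distinct intervals of monotonicity. Hence, for $|v|\neq4\mathsf G/(\pi\rho)$,
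\begin{equation}\label{eq:Pointwise}
\frac Ln\,\E_\omega Z_{\rho L}(S')\longrightarrow\frac{|v|}q\,\mathbf 1_{\{|v|<4\mathsf G/(\pi\rho)\}}.
\end{equation}

To dominate the left side, note that $Z_{\rho L}(S')\leq Z_{\rho L/2}(\Sigma)$ on all arcs when $L$ is large. The $\Phi_N$ are uniformly bounded, so this vanishes for $|v|>C/\rho$. Also, $q\omega/2$ is uniformly distributed modulo $1$, and $\|\Phi_N'\|_1\leq\|\Phi_N'\|_2\leq C$. Therefore
\[
\E_\omega Z_{\rho L/2}(\Sigma)\leq\frac2{\rho L}\sum_j\E_\omega|\Sigma_{j+1}-\Sigma_j|\leq\frac{Cn}{\rho qL}.
\]
Since $d\theta=dv/(q^2L)$ and $\sum_{p/q}q^{-3}<\infty$, dominated convergence and \eqref{eq:Pointwise} give
\[
\lim_{L\to\infty}\frac{L^2}n\E Z_{\rho L}(S')=\frac{16\mathsf G^2}{\pi^2\rho^2}\sum_{p/q,\ q\ \mathrm{even}}\frac1{q^3}.
\]
The sum of $q^{-3}$ over all reduced fractions in $\T$ is $\zeta(2)/\zeta(3)$. Its Euler factor at $2$ is $7/6$, so the even denominators contribute one seventh of it. The limit is thus $8\mathsf G^2/(21\zeta(3)\rho^2)$.
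\end{proof}

\end{document}
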